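\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\bE}{\mathbb{E}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cX}{\mathcal{X}}
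\newcommand{\cY}{\mathcal{Y}}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\TC}{\mathrm{TC}}
\newcommand{\HH}{\mathrm{HH}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Perf}{\mathrm{Perf}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\map}{\mathrm{map}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\id}{\mathrm{id}}
\newcommand{\Sg}{\mathrm{Sg}}\newcommand{\St}{\mathrm{St}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\cpt}[1]{\Sp^{\omega}_{K(#1)}}
\newcommand{\tw}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\fib}{fib}

\title[Lichtenbaum--Quillen at height $p-1$]{The Lichtenbaum--Quillen property
for the chromatic tower at height $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebraic $K$-theory of compact $K(p-1)$-local spectra has the Lichtenbaum--Quillen property, for every odd prime $p$. This is the first height at which the Morava stabilizer group has infinite cohomological dimension. We deduce that $K(L_n\bS)$ agrees with its $L_{n+1}^f$-localization in high degrees for all $n\le 2p-3$, and we verify the Ausoni--Rognes redshift conjecture for a higher real $K$-theory of height $p-1$. The proof uses a localization sequence modeled on the residue sequence of logarithmic $\TC$. Its residue ring is singular, and we decompose the resulting singularity categories into pieces governed by graded fields of characteristic $p$.
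\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Waldhausen~\cite{Wal84} proposed to study the algebraic $K$-theory of the sphere spectrum one chromatic height at a time. The tower of spectra $K(L_n\bS)$ begins with $K(\bQ)$, and its $n$-th layer is the $K$-theory of the category $\cpt n$ of compact $K(n)$-local spectra. The Lichtenbaum--Quillen conjecture, now a theorem of Rost and Voevodsky~\cite{Voe11}, says that $K(\bQ)$ is $L_1$-local in high degrees. Ausoni and Rognes~\cite{AR08} predicted the same behavior at every height: if $B$ is a suitably finite $K(n)$-local $\bE_\infty$-ring and $V$ is a finite complex of type $n+1$, then $V\otimes K(B)$ should be $v_{n+1}$-periodic in high degrees. Results of this kind are known for topological $K$-theory~\cite{AR02,BM08}, for $\mathrm{BP}\langle n\rangle$~\cite{HW22,AK26}, and for Morava $K$-theory~\cite{AKHW}. The height one layer of the tower is analyzed in~\cite{Lev22,BHLS23}.

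The topological cyclic homology of an $E(n)$-local ring carries no $v_{n+1}$-periodic information. One therefore passes to a connective ring and compares the two through a localization sequence. Rognes, Sagave and Schlichtkrull~\cite{RSS25} construct such sequences in logarithmic $\TC$, and Lundemo~\cite{Lun25} relates them to $K$-theory. This method works well when the residue ring is regular.

For the $K(n)$-local category, the natural residue ring is the twisted Iwasawa algebra of the Morava stabilizer group. When $p-1$ divides $n$, this group contains an element of order $p$ that acts trivially on the residue field of Lubin--Tate space. This is wild ramification, and it makes the residue ring singular. D\'evissage then applies to all bounded modules and trace methods apply to perfect modules, but these no longer fit in one localization sequence. In this paper we overcome this difficulty at the first wild height.

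\subsection{Main results}
Throughout, $p$ is an odd prime. We say that a $p$-local spectrum $W$ \emph{has the Lichtenbaum--Quillen property at height $m$} if the fiber of $W\to L_m^fW$ is bounded above. For $V$ of type $m$, this implies that $V\otimes W\to v_m^{-1}V\otimes W$ is an isomorphism on homotopy groups in high degrees.

\begin{theorem}\label{thm:main}
The spectrum $K(\cpt{p-1})_{(p)}$ has the Lichtenbaum--Quillen property at height $p$. For every $n\le 2p-3$, the spectrum $K(L_n\bS)_{(p)}$ has the Lichtenbaum--Quillen property at height $n+1$.
\end{theorem}

For example, the theorem covers $L_2\bS$ and $L_3\bS$ at the prime $3$. The proof also gives a wildly ramified case of the Ausoni--Rognes conjecture. Let $\mu\subset\bZ_p^\times$ be the group of roots of unity.

\begin{theorem}\label{thm:EO}
Let $B=E_{p-1}^{h(\mu\times C_p)}$. Then $K(B)_{(p)}$ has the Lichtenbaum--Quillen property at height $p$.
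\end{theorem}

These results fall short of the full conjecture. We do not treat $p=2$, the wild heights from $2p-2$ on, or the category of all perfect $L_{K(n)}\bS$-modules, and our bounds on degrees are not explicit.

\subsection{The singularity categories}
Let $r$ be the connective cover of $\End(E_n^{h\mu})$ and let $\Lambda=\pi_0r$. The map from the invertible bimodule $\tau_{>0}r$ to $r$ plays the role of the Picard-graded prelog structures of~\cite{RSS25}. Let $\cT$ be the category of bounded $r$-modules with finite homotopy groups, let $\cP$ be the category of perfect $r$-modules with finite homotopy groups, and let $\cD$ be generated by both. There are localization sequences
\[
\cT\longrightarrow\cD\longrightarrow(\cpt n)^{\mathrm{op}}
\qquad\text{and}\qquad
\cP\longrightarrow\cD\longrightarrow\Sg\,.
\]
The \emph{singularity category} $\Sg$ vanishes when $p-1\nmid n$. At height $p-1$ it is a nonzero category with unbounded mapping spectra, and the Dundas--Goodwillie--McCarthy theorem does not apply to it.

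Our main observation is that $\Sg$ is nevertheless simple. The Hopkins--Miller differentials turn the $C_p$-Tate construction on $\tau_{\ge0}E_{p-1}^{h\mu}$ into a graded field of period $2p$. This field is the first member of an exceptional sequence of length $p-1$, which is invariant under the normalizer of $C_p$. It follows that $\Sg$ has a semiorthogonal decomposition into $p-1$ categories with regular connective models. These categories are even $\bF_p$-linear, because the period $2p$ exceeds the dimension $p-1$ of the normalizer. We obtain the following trace theorem.

\begin{theorem}\label{thm:trace}
Let $n=p-1$ and let $V$ be a finite complex of type at least $2$. The maps
\[
V\otimes K(\cpt n)\longleftarrow V\otimes K(\cD)\longrightarrow V\otimes\TC(\cD)
\]
are isomorphisms on homotopy groups in high degrees.
\end{theorem}

\subsection{Relation to earlier work}
The first localization sequence goes back, for regular rings, to Blumberg--Mandell~\cite{BM08} and Barwick--Lawson~\cite{BL14}. We bound $\TC$ by combining a Segal conjecture with the vanishing of the canonical map, following Hahn--Wilson~\cite{HW22}. Trace methods with supports are handled by the resolution technique of Levy--Sosnilo~\cite{LS25}. That paper announces work of Levy expressing the $K$-theory of certain $K(n)$-local categories through $\TC$. We include the heights not divisible by $p-1$ because they occur in the tower, and we claim no priority for them.

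At height $p-1$ we rely on the calculations of Hopkins and Miller~\cite{Nav10,HMS17}, and on the work of Henn~\cite{Hen07} and Symonds~\cite{Sym04} on the stabilizer group. Our exceptional sequence is analogous to those found by Orlov~\cite{Orl09} for graded Gorenstein rings.

\subsection{Organization}
Section~\ref{sec:TC} gives a boundedness criterion for $\TC$. Section~\ref{sec:models} sets up connective models and their singularity categories, and Section~\ref{sec:Kn} constructs the model for $\cpt n$. Section~\ref{sec:Tate} contains the exceptional sequence. In Section~\ref{sec:final} we identify the singularity categories and prove the three theorems.

\subsection*{Notation and conventions}
Spectra are $p$-local. Categories are stable $\infty$-categories with mapping spectra $\map(-,-)$, and a set of objects \emph{generates} a small category if it does so as a thick subcategory. Localization sequences are exact up to idempotent completion, and $K$ is nonconnective $K$-theory. For $X=\THH(\cC)$, bounded below or not, we set
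\[
\TC(\cC)=\fib\bigl(\mathrm{can}-\varphi^{h\bT}\colon X^{h\bT}\to (X^{tC_p})^{h\bT}\bigr)^\wedge_p
\]
as in~\cite{NS18}. The fiber $\Kinv$ of the trace $K\to\TC$ is a localizing invariant. We only use it after smashing with torsion complexes, and we leave its $p$-completion implicit.

\section{A boundedness criterion for topological cyclic homology}\label{sec:TC}
In this section we reduce the boundedness of $\TC$ to a property of bimodules that is stable under extensions and retracts.

\begin{definition}
A spectrum $W$ is \emph{negligible} if $V\otimes W$ is bounded above for some nonzero finite spectrum $V$. A category $\cC$ is \emph{trace-bounded} if $\Kinv(\cC)$ is negligible.
\end{definition}

Negligible spectra form a thick subcategory. So if two terms of a localization sequence are trace-bounded, then the third is too.

\begin{lemma}\label{lem:type}
Let $W$ be negligible, with $T(j)\otimes W=0$ for all $j\ge m$. Then $V\otimes W$ is bounded above for every finite $V$ of type at least $m$.
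\end{lemma}
\begin{proof}
Let $U$ have type $j\ge m$, let $v$ be a $v_j$-self map of $U$, and suppose that $U/v\otimes W$ is bounded above. Then $v$ acts bijectively on $\pi_*(U\otimes W)$ in high degrees, so these groups agree with those of $v^{-1}U\otimes W=0$. The claim follows by descending induction on $j$, using the thick subcategory theorem~\cite{HS98}.
\end{proof}

\subsection{Frobenius with coefficients}
Let $\lambda$ be the standard character of $\bT$ and let $a\colon S^0\to S^\lambda$ be its Euler class. A spectrum $Y$ with an action of $C_p$ or of $\bT$ is \emph{nilpotent} if $a^N\otimes Y$ is equivariantly null for some $N$. Nilpotent objects form a thick subcategory that contains the induced objects.

Let $\cC=\Perf(C)$ for an $\bE_1$-ring $C$. We identify $C$-bimodules $M$ with colimit-preserving endofunctors of $\Ind(\cC)$, and write $M^m$ for the $m$-fold composite. We recall the following from~\cite[\S6]{KMN23}. The spectrum $\THH(\cC;M^m)$ has a $C_m$-action, and there is a natural Frobenius map
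\[
\varphi_M\colon\THH(\cC;M)\longrightarrow\THH(\cC;M^p)^{tC_p}.
\]
For $M=\id$ these come from the cyclotomic structure. For functors $f$ and $g$ in opposite directions there are equivariant equivalences $\THH(\cC;(gf)^m)\simeq\THH(\cC';(fg)^m)$, compatible with Frobenius. We put
\[
\Phi(M)=\fib(\varphi_M)\qquad\text{and}\qquad\Psi(M)=\THH(\cC;M^{p^2})^{tC_p},
\]
where $\Psi(M)$ carries the residual action of $C_{p^2}/C_p\cong C_p$.

\begin{definition}
A bimodule $M$ is \emph{admissible} if $\Phi(M)$ is bounded above and $\Psi(M)$ is nilpotent.
\end{definition}

Thus $gf$ is admissible if and only if $fg$ is.

\begin{lemma}\label{lem:exact}
The functor $\Phi$ is exact, and $\Psi$ is exact modulo nilpotent objects. In particular, admissible bimodules form a thick subcategory.
\end{lemma}
\begin{proof}
Let $m$ be $p$ or $p^2$. A cofiber sequence $M'\to M\to M''$ induces a finite equivariant filtration of $\THH(\cC;M^m)$. Its extreme layers are $\THH(\cC;M'^m)$ and $\THH(\cC;M''^m)$. The other layers are sums of spectra induced from proper subgroups of $C_m$. Their $C_p$-Tate constructions vanish if $m=p$, and are induced if $m=p^2$.
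\end{proof}

\begin{lemma}\label{lem:nilp}
Let $Y$ be a spectrum with $\bT$-action whose restriction to $C_p$ is nilpotent. Then $U\otimes Y$ is nilpotent for $\bT$, for some nonzero finite spectrum $U$.
\end{lemma}
\begin{proof}
The cofiber of $(\bT/C_p)_+\to S^0$ is the map $\theta a\colon S^0\to S^{\lambda^p}$, where $\theta\colon S^\lambda\to S^{\lambda^p}$ is the $p$-th power map. By assumption some $a^N$ is null on $(\bT/C_p)_+\otimes Y$. Hence $a^N=z\theta a$ for some $z$ in the representation-graded endomorphism ring of $Y$. Since $a$ and $\theta$ are central in this ring, we get
\begin{equation}\label{eq:aM}
a^{M}=z^j\theta^ja\qquad\text{for } j\ge1 \text{ and } M=j(N-1)+1\,.
\end{equation}

By~\cite{Mit85} there are nonzero finite spectra with cohomology free over any given finite sub-Hopf algebra $A(m)$ of the Steenrod algebra. By~\cite{MW81} we can therefore choose $U$ so that the Adams $E_2$-term of $\End(U)$ vanishes for $s>(t-s)/2N+c$, with $c$ a constant.

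We claim that $\theta^j\otimes U$ is divisible by $a^M$ when $j$ is large. The obstruction is its restriction along $S(M\lambda)_+\to S^0$. This is a nonequivariant map
\[
Z_j\to Z_{j-1}\to\dots\to Z_0\to\bS\to\End(U)\,,
\]
where $Z_i$ is the Thom spectrum of $i(\lambda-\lambda^p)$ over $\mathbb{C}P^{M-1}$. Each map $Z_i\to Z_{i-1}$ has fiberwise degree $p$, so it is zero in mod $p$ cohomology. The obstruction therefore has Adams filtration at least $j$. Since $Z_j$ has dimension $2j(N-1)$, it vanishes once $j>j(N-1)/N+c$. This proves the claim.

By~\eqref{eq:aM} we now have $a^M=ha^M$ on $U\otimes Y$, where $h$ is a multiple of $a$. The underlying map of $h$ is null, so $1-h$ is invertible and $a^M=0$.
\end{proof}

\begin{proposition}\label{prop:criterion}
If $V\otimes\id_{\cC}$ is admissible for some nonzero finite spectrum $V$, then $\TC(\cC)$ is negligible.
\end{proposition}
\begin{proof}
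Exact functors commute with $V\otimes(-)$. So by Lemma~\ref{lem:exact}, the spectrum $V\otimes\Phi(\id)$ is bounded above and $V\otimes\THH(\cC)^{tC_p}$ is nilpotent for $C_p$. Choose $U$ as in Lemma~\ref{lem:nilp} and set $X=U\otimes V\otimes\THH(\cC)$. In the $\bT$-equivariant fiber sequence
\[
X'\longrightarrow X\xrightarrow{\ \varphi\ }X^{tC_p}
\]
the first term is bounded above, and the last is killed by some $a^M$. Hence $a^M\colon X\to S^{M\lambda}\otimes X$ lifts to $S^{M\lambda}\otimes X'$. The map $\mathrm{can}$ factors through $(a^M)^{h\bT}$, because $a$ induces an equivalence on $C_p$-Tate constructions. It therefore factors through the bounded above spectrum $(S^{M\lambda}\otimes X')^{h\bT}$. So in high degrees $\mathrm{can}$ is zero, while $\varphi^{h\bT}$ is an isomorphism.
\end{proof}

\subsection{Linear bimodules}
For an $\bF_p$-algebra $C$, a \emph{linear} bimodule is a module over $C\otimes_{\bF_p}C^{\mathrm{op}}$. A spectrum is \emph{coconnective} if its homotopy vanishes in positive degrees.

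\begin{proposition}\label{prop:linear}
Let $C$ be an $\bF_p$-algebra and let $M$ be a linear bimodule.
\begin{enumerate}[(i)]
\item The spectrum $\Psi(M)$ is nilpotent.
\item If $C$ and $M$ are coconnective and $\pi_0C$ is a finite product of finite fields, then $M$ is admissible.
\end{enumerate}
\end{proposition}
\begin{proof}
The spectra $\THH(C;M^m)$ are equivariant $\THH(\bF_p)$-modules. So $\Psi(M)$ is a module over the ring $\THH(\bF_p)^{tC_p}\simeq\bZ^{tC_p}$ \cite[Cor.~IV.4.13]{NS18}. The Tate construction of this ring vanishes~\cite[\S I.2]{NS18}, which means that a power of $a$ kills its unit. This proves (i).

For (ii), put $C_0=\pi_0C$ and let $\bar C$ be the cofiber of $C_0\to C$. Then $\Sigma\bar C$ is coconnective, and $C_0$ is separable over $\bF_p$. The normalized bar constructions relative to $C_0$ show that $M\otimes_CM'$ and $\HH(C/\bF_p;M)$ are coconnective whenever $M$ and $M'$ are.

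We first show that $\Phi$ preserves filtered colimits of coconnective linear bimodules $M_i$. Let $x\in\pi_2\THH(\bF_p)^{h\bT}$ lift B\"okstedt's generator. It maps to zero in $\pi_2\THH(\bF_p)^{tC_p}$ under the canonical map~\cite[Cor.~IV.4.13]{NS18}. Hence it acts as zero on the cofiber of
\[
\colim_i\THH(C;M_i^p)^{tC_p}\longrightarrow\bigl(\colim_i\THH(C;M_i^p)\bigr)^{tC_p}.
\]
It also acts invertibly there. Indeed, $\THH(C;M_i^p)/x\simeq\HH(C/\bF_p;M_i^p)$ is coconnective, and the Tate construction preserves filtered colimits of coconnective spectra. So the cofiber is zero.

The bar resolution writes $M$ as a sequential colimit of coconnective bimodules, with layers $C\otimes_{C_0}Q$ for $Q=(\Sigma\bar C)^{\otimes_{C_0}q}\otimes_{C_0}M$. Each layer is a retract of $C\otimes_{\bF_p}Q$. By cyclic invariance, $\Phi(C\otimes_{\bF_p}Q)$ is the value of $\Phi$ on the coconnective linear $\bF_p$-bimodule $Q$. This is a sum of desuspensions of the fiber of $\THH(\bF_p)\to\THH(\bF_p)^{tC_p}$, which is coconnective because this map inverts $x$. Hence $\Phi(M)$ is coconnective.
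\end{proof}

\section{Connective models}\label{sec:models}
Our next aim is to compare a periodic category with its connective model and its residue ring, without assuming regularity.

\begin{definition}
A \emph{periodic pair} $(R,\cA)$ consists of the following data. The $\bE_1$-ring $R$ has homotopy concentrated in degrees divisible by some $d\ge2$, has a unit of degree $d$, and $\Lambda=\pi_0R$ is Noetherian. The class $\cA$ is a Serre class of finitely generated left $\Lambda$-modules, stable under tensoring with the invertible bimodules $\omega^j=\pi_{jd}R$ for $j\in\bZ$.
\end{definition}

\begin{construction}
Let $r=\tau_{\ge0}R$. The $r$-bimodules $I^j=\tau_{\ge jd}R$ are the tensor powers of the invertible bimodule $I=I^1$, and the cofiber of $I\to r$ is $\Lambda$. Among the $r$-modules with all homotopy groups in $\cA$, let $\cT$ consist of the bounded ones and $\cP$ of the perfect ones. Let $\cD$ be generated by $\cT$ and $\cP$, and let $\cC\subseteq\Perf(R)$ be generated by $R\otimes_r\cP$. Define categories $\cP_0\subseteq\cT_0$ of $\Lambda$-module spectra in the same way. The \emph{singularity categories} of the pair are
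\[
\Sg=\cD/\cP\qquad\text{and}\qquad\Sg_0=\cT_0/\cP_0\,.
\]
Both vanish if all modules in $\cA$ have finite projective dimension.
\end{construction}

\begin{lemma}\label{lem:loc}
The sequence $\cT\to\cD\to\cC$ is a localization sequence.
\end{lemma}
\begin{proof}
We have $R=\colim_jI^{-j}$, so $R\otimes_r\cT=0$. For $M'\in\cP$, the maps in the sequence $I^{-j}\otimes_rM'$ have cofibers in $\cT$. For $M\in\cT$ the map $I^j\otimes_rM\to M$ is null when $j$ is large, for connectivity reasons, so $\colim_j\map_r(M,I^{-j}\otimes_rM')=0$. This colimit therefore computes $\map_{\cD/\cT}(M,M')$ for all $M\in\cD$. For $M\in\cP$ it equals $\map_r(M,R\otimes_rM')$.
\end{proof}

\subsection{Trace methods with supports}
The following condition compensates for the fact that $r$ need not lie in $\cP$.

\begin{definition}\label{def:enough}
A periodic pair \emph{has enough perfect modules} if there is a $c\ge0$ with the following property: for each $M\in\cP$, every element of $\pi_0M$ is in the image of a map $P\to M$ with $P\in\cP$ of Tor-amplitude in $[0,c]$.
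\end{definition}

\begin{lemma}\label{lem:enough}
Let $P_\infty$ be a finite sum of shifts of $r$ that has $r$ as a summand. Suppose that $P_\infty$ maps to a cofiltered diagram of modules $P_i\in\cP$ of Tor-amplitude in $[0,c]$, and that
\[
\colim_i\map_r(P_i,M)\longrightarrow\map_r(P_\infty,M)
\]
is an equivalence for all $M\in\cA$. Then the pair has enough perfect modules.
\end{lemma}
\begin{proof}
The map is an equivalence for all $M\in\cT$. By the uniform bound on amplitudes, $\pi_0$ of either side depends only on a fixed Postnikov truncation of $M$. So the map is bijective on $\pi_0$ for $M\in\cP$.
\end{proof}

The proof of the next result is the resolution procedure of Levy and Sosnilo~\cite{LS25}, which we spell out in the case at hand.

\begin{proposition}\label{prop:DGM}
If the pair has enough perfect modules, then $\Lambda\otimes_r(-)$ induces an equivalence $\Kinv(\cP)\simeq\Kinv(\cP_0)$.
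\end{proposition}
\begin{proof}
Consider an adjunction $f\colon\cX\rightleftarrows\cY\colon g$ of small categories such that $f\cX$ generates $\cY$. Suppose given an autoequivalence $L$ of $\cX$, a cofiber sequence $\Sigma^dL\to\id\to gf$, and a generating set $S=LS$ of $\cX$ such that:
\begin{enumerate}[(a)]
\item $\map(s,s')$ is $(-c)$-connective for all $s,s'\in S$;
\item if $x\in\Ind(\cX)$ and $\map(s,x)$ is connective for all $s\in S$, then $x$ lies in the closure of $S$ under colimits and extensions.
\end{enumerate}
We show by induction on $c$ that $\Kinv(f)$ is an equivalence.

If $c=0$, then $S$ and $fS$ have connective mapping spectra, and $f$ is bijective on their $\pi_0$. The claim is then the Dundas--Goodwillie--McCarthy theorem~\cite{DGM13}, in the form given in~\cite{ES22}. This case does not use (b).

Let $c>0$. The set $S$ generates a weight structure on $\Ind(\cX)$, in which $x$ has weight $\ge0$ if and only if all $\map(s,x)$ are connective. It restricts to the $\kappa$-compact objects for a large regular cardinal $\kappa$; see~\cite[\S1]{LS25}. Let $H=LH$ be the $\kappa$-compact part of its heart, and let $\cB\subseteq\Ind(\cX)$ and $\cB'\subseteq\Ind(\cY)$ be generated by $H$ and $fH$. The objects of $S$ have weights in $[-c,0]$, so $\cX\subseteq\cB$ and $\cY\subseteq\cB'$. The data $(f,g,L)$ restrict to $\cB$ and $\cB'$, and $\Kinv(\cB)\simeq\Kinv(\cB')$ by the case $c=0$. They also descend to $\cB/\cX$ and $\cB'/\cY$. It remains to check that the image of $H$ in $\cB/\cX$ satisfies (a) for $c-1$, and (b).

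For $h\in H$, let $\Theta_h$ be the colimit-preserving extension to $\Ind(\cX)$ of the functor $\map(h,-)$ on $\cX$. For $h'\in H$ there is a cofiber sequence
\[
\Theta_h(h')\longrightarrow\map_{\cB}(h,h')\longrightarrow\map_{\cB/\cX}(h,h')\,.
\]
The spectra $\Theta_h(s)$ are $(-c)$-connective, and hence so is $\Theta_h(h')$ by (b). The third term is therefore $(1-c)$-connective. Condition (b) holds for $H$ in $\Ind(\cB)$, since $H$ has connective mapping spectra, and it passes to the localization $\Ind(\cB/\cX)$. This completes the induction.

Now take $\cX=\cP$ and $\cY=\cP_0$, with $g$ the restriction functor and $L=\Sigma^{-d}I\otimes_r(-)$. The Ind-completions are localizing subcategories of modules, on which $g$ is conservative. So $f\cP$ generates $\cP_0$. Let $S$ consist of the objects of Tor-amplitude in $[0,c]$, so that (a) holds. The property in Definition~\ref{def:enough} extends to all $M\in\Ind(\cP)$. Therefore $S$ generates, and any $x$ as in (b) is a connective module. Such a module receives a $\pi_0$-surjection from a sum of objects of $S$. Iterating this on the cofiber gives (b).
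\end{proof}

\subsection{The bounded modules}
We now apply the criterion of Section~\ref{sec:TC}.

\begin{lemma}\label{lem:reduce}
Suppose that $\Lambda$ is $p$-torsion free and that $V\otimes R=0$ for some nonzero finite $V$. Let $\cS$ be the category of bounded $\Lambda/p$-module spectra with homotopy groups in $\cA$. Suppose that $\cT$, $\cT_0$ and $\cS$ each have a generator, and that the endofunctors $\omega^j\otimes(-)$ of $\cS$ are admissible. Then $\TC(\cT)$ and $\TC(\cT_0)$ are negligible.
\end{lemma}
\begin{proof}
Any $r$-bimodule that is a retract of a finite extension of shifts of the $I^j$ acts on $\cT$. The spectrum $V\otimes r$ is bounded above, since $V\otimes R=0$. So for large $j$ the bimodule map $V\otimes I^j\to V\otimes r$ is null, and $V\otimes r$ is a retract of $V\otimes r/I^j$. It follows that $\bS/p\otimes V\otimes\id_{\cT}$ lies in the thick subcategory generated by the bimodules $\omega^j/p$.

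The bimodule $\omega^j/p$ acts as $i_*\omega^ji^*$, where $i^*\colon\cT\rightleftarrows\cS\colon i_*$ are extension and restriction along $r\to\Lambda/p$. It is admissible if and only if $\omega^ji^*i_*$ is. The bimodule $\Lambda/p\otimes_r\Lambda/p$ has homotopy $\Lambda/p$ in degrees $0$ and $1$, and $\omega^1/p$ in degrees $d$ and $d+1$. Its Postnikov filtration shows that $\omega^ji^*i_*$ is admissible. Now apply Proposition~\ref{prop:criterion}. The argument for $\cT_0$ is the same, starting from $\bS/p\otimes\Lambda=\Lambda/p$.
\end{proof}

\begin{proposition}\label{prop:T}
Suppose that $\cA$ consists of finite modules and has finitely many simple objects. Suppose also that either $R$ is an $\bF_p$-algebra, or that $\Lambda$ is $p$-torsion free and $V\otimes R=0$ for some nonzero finite $V$. Then $K(\cT)/p$ is bounded, and $\cT$ and $\cT_0$ are trace-bounded.
\end{proposition}
\begin{proof}
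By the theorem of the heart~\cite{Bar15,AGH19} and d\'evissage, $K(\cT)\simeq K(\cT_0)$ is a finite sum of $K$-theory spectra of finite fields of characteristic $p$. It is therefore bounded modulo $p$.

The sum of the simple modules generates $\cT$, $\cT_0$ and, in the second case, $\cS$. Its endomorphism ring in each category is coconnective, with $\pi_0$ a product of finite fields. A $t$-exact endofunctor corresponds to a coconnective bimodule. In the first case, Proposition~\ref{prop:linear} shows that the identity functors of $\cT$ and $\cT_0$ are admissible. In the second case, it verifies the hypothesis of Lemma~\ref{lem:reduce}. In both cases $\TC(\cT)$ and $\TC(\cT_0)$ are negligible.
\end{proof}

\begin{corollary}\label{cor:model}
Suppose that a periodic pair has enough perfect modules, and that $\cT$, $\cT_0$, $\Sg$ and $\Sg_0$ are trace-bounded. Then $\cD$ and $\cC$ are trace-bounded.
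\end{corollary}
\begin{proof}
We obtain the property successively for $\cP_0$, for $\cP$ by Proposition~\ref{prop:DGM}, for $\cD$, and for $\cC$ by Lemma~\ref{lem:loc}.
\end{proof}

\section{A model for the \texorpdfstring{$K(n)$}{K(n)}-local category}\label{sec:Kn}
In this section $n\ge1$ is either \emph{tame}, meaning that $p-1\nmid n$, or equal to $p-1$. Let $E$ be the Lubin--Tate spectrum of the Honda formal group over $k=\bF_{p^n}$, and let $\bG$ be the extended stabilizer group. Put
\[
d=2p-2\,,\qquad A=E^{h\mu}\,,\qquad G=\bG/\mu\,,\qquad R=\End(A)\,.
\]
Then $A_*$ is the part of $E_*$ in degrees divisible by $d$, and $E$ is a finite sum of even shifts of $A$. The homotopy of $\End(E)$ is the completed twisted group ring $E_*\tw{\bG}$ \cite{Hov04}. Hence $\pi_*R=A_*\tw G$. The ring $\Lambda=E_0\tw G$ is profinite, Noetherian and $p$-torsion free, with finitely many simple modules, all of them finite (compare~\cite[\S5]{HSt99}). We let $\cA$ be the class of all finite $\Lambda$-modules. Since $V\otimes R=0$ when $V$ has type $n+1$, Proposition~\ref{prop:T} applies to $(R,\cA)$.

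\subsection{The normalizer of \texorpdfstring{$C_p$}{Cp}}
For $n=p-1$ we use the following facts; the first two are reviewed in~\cite{BLLLSZ}.
\begin{enumerate}[(1)]
\item There is a subgroup $C_p\subset\bG$, unique up to conjugacy. The image in $G$ of its normalizer is $N=(C_p\times\bZ_p^n)\rtimes F$. Here $F$ is finite of order prime to $p$, and acts on $\bZ_p^n$ through the regular representation of $\mathrm{Aut}(C_p)$ \cite[Prop.~20]{Hen07}.
\item For finite discrete $p$-primary modules $M$, the restriction map $H^s(G;M)\to H^s(N;M)$ is bijective for $s>n^2$ \cite[Thm.~1.3]{Sym04}.
\item There is a finite spectrum $Y$ with one cell in each of the dimensions $0,d,\dots,(p-1)d$ such that $E_0Y$ is free over the twisted group ring $E_0[C_p]$ \cite{Cha19}. The same then holds for the dual module $A^0Y$.
\end{enumerate}
The integral regular representation gives a dense subgroup of $N$, and we write
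\[
N_0=(C_p\times\bZ^n)\rtimes F\qquad\text{and}\qquad\Gamma=N_0/C_p=\bZ^n\rtimes F\,.
\]
Both are regarded as discrete groups. The groups $N$ and $N_0$ have the same cohomology with coefficients as in (2). For tame $n$ we set $Y=\bS$.

\begin{lemma}\label{lem:Ext}
There is a constant $c_0$ such that the following holds for all $M,M'\in\cA$. If $n$ is tame, then $\map_\Lambda(M,M')$ is $(-c_0)$-connective. If $n=p-1$, then the fiber of
\[
\map_\Lambda(M,M')\longrightarrow\bigl(\map_{E_0}(M,M')^{tC_p}\bigr)^{h\Gamma}
\]
is $(-c_0)$-connective.
\end{lemma}
\begin{proof}
The source is the continuous $G$-cohomology of the complex $W=\map_{E_0}(M,M')$. This complex has finite homotopy groups, concentrated in degrees $[-n,0]$. For tame $n$, the small stabilizer group has cohomological dimension $n^2$, and taking Galois invariants is exact on semilinear modules. This gives the first claim. For $n=p-1$, fact (2) shows that the map to $W^{hN_0}$ has $(-n^2-n-1)$-connective fiber. The fiber of $W^{hN_0}\to(W^{tC_p})^{h\Gamma}$ is $(W_{hC_p})^{h\Gamma}$, which is $(-2n)$-connective.
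\end{proof}

Projective dimension over $\Lambda$ is detected by $\Ext$ into simple modules. For $n=p-1$ the module $M\otimes_{E_0}A^0Y$ is induced from $E_0$ to $E_0[C_p]$, so its Tate terms vanish. We obtain:

\begin{corollary}\label{cor:pd}
For $M\in\cA$, the finite $\Lambda$-module $M\otimes_{E_0}A^0Y$ has projective dimension at most $c_0$, and it surjects onto $M$.\qed
\end{corollary}

\begin{proposition}\label{prop:Kn}
The pair $(R,\cA)$ has enough perfect modules, and $\cC\simeq(\cpt n)^{\mathrm{op}}$.
\end{proposition}
\begin{proof}
By~\cite[\S\S2, 4]{HSt99}, the spectrum $E$ is a filtered colimit of finite spectra with even cells, and $\bS$ is $K(n)$-equivalent to a colimit of duals of generalized Moore spectra of type $n$. So $E$ is $K(n)$-equivalent to a filtered colimit of finite spectra $Z_i$ with $A^*Z_i$ finite in each degree. Set
\[
P_i=\tau_{\ge0}\map(Z_i\otimes Y,A)\qquad\text{and}\qquad P_\infty=\tau_{\ge0}\map(E\otimes Y,A)\,.
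\]
The module $P_\infty$ is a finite sum of shifts of $r$, and has $r$ as a summand.

For an $R$-module $M$ we have $\Lambda\otimes_r\tau_{\ge0}M\simeq\tau_{[0,d-1]}M$. Hence the homotopy groups of $\Lambda\otimes_rP_i$ lie in degrees $[0,d-1]$, and have the form in Corollary~\ref{cor:pd}. So $\Lambda\otimes_rP_i$ is perfect of Tor-amplitude in $[0,c_0+d]$. The same then holds for the connective module $P_i$.

By finiteness, $\pi_*(\Lambda\otimes_rP_\infty)=\lim_i\pi_*(\Lambda\otimes_rP_i)$. For a finite module $M$, the continuous groups $\Ext^*_\Lambda(-,M)$ take cofiltered limits of finite modules to colimits~\cite{Bru66}. They agree with the ordinary $\Ext$ groups on finitely generated modules. This verifies the hypothesis of Lemma~\ref{lem:enough}.

The functor $\map(-,A)$ identifies $\Perf(R)^{\mathrm{op}}$ with the thick subcategory of $K(n)$-local spectra generated by $A$. An object of $\cC$ corresponds to a spectrum whose $E$-cohomology is finite in each degree, and such a spectrum is compact~\cite[Thm.~8.5]{HSt99}. The category $\cC$ is nonzero, as it contains the modules $\map(Z_i\otimes Y,A)$. Finally, $\cpt n$ has no proper nonzero thick subcategory, because the $K(n)$-local category has no proper nonzero localizing subcategory~\cite[Thm.~7.5]{HSt99}.
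\end{proof}

\section{The Tate category at height \texorpdfstring{$p-1$}{p-1}}\label{sec:Tate}
From now on $n=p-1$, so that $d=2n$. The purpose of this section is to construct the exceptional sequence. We write
\[
\ell=\tau_{\ge0}A\,,\qquad\ell(j)=\tau_{\ge jd}A\,,\qquad\cO(j)=A_{jd}\,.
\]
The $\ell(j)$ are the tensor powers of an invertible $N_0$-equivariant $\ell$-module, and there are equivariant cofiber sequences
\begin{equation}\label{eq:layers}
\ell(j+1)\longrightarrow\ell(j)\longrightarrow\Sigma^{jd}\cO(j)\,.
\end{equation}

\subsection{The Hopkins--Miller calculation}
By~\cite[\S2]{Nav10} and~\cite[Prop.~2.6, Lem.~2.8]{HMS17}, the Tate spectral sequence for $E^{tC_p}$ has
\[
\hat H^*(C_p;E_*)=k[\alpha,\beta^{\pm1},\delta^{\pm1}]/(\alpha^2)\,,
\]
with $\alpha$, $\beta$, $\delta$ in bidegrees $(s,t)=(1,2n)$, $(2,2pn)$, $(0,2p)$. The classes $\alpha$, $\beta$ and $\delta^p$ are infinite cycles. Up to units, the differentials are generated by
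\[
d_{2p-1}(\delta)=\alpha\beta^n\delta^{1-n^2}\qquad\text{and}\qquad d_{2n^2+1}(\alpha\delta^{n^3})=\beta^{n^2+1}.
\]
In particular $A^{tC_p}=0$. Put $b=\delta^n\beta^{-1}$, which has bidegree $(-2,0)$. Reading off internal degrees gives
\begin{equation}\label{eq:gap}
\pi_*\cO(0)^{tC_p}=k[b^{\pm1}]\qquad\text{and}\qquad\cO(j)^{tC_p}=0\quad\text{for }2-p\le j\le-1\,.
\end{equation}

\begin{proposition}\label{prop:field}
The map $\ell^{tC_p}\to E_0^{tC_p}$ identifies $\pi_*\ell^{tC_p}$ with the graded field $k[b^{\pm p}]$.
\end{proposition}
\begin{proof}
The Tate spectral sequence for $\ell$ has $E_2=k[b^{\pm1},\beta,\alpha]/(\alpha^2)$, which injects into the $E_2$-term for $E$. Hence its first differential is $d_{2p-1}(b)=\alpha b^{1-n}$, up to a unit. The homology is
\[
k[b^{\pm p},\beta,\gamma]/(\gamma^2)\qquad\text{with }\gamma=\alpha b^{-n}.
\]
This again injects into the corresponding page for $E$. Since $\alpha\delta^{n^3}=\gamma b^{np}\beta^{n^2}$, the next differential is $d_{2n^2+1}(\gamma b^{np})=\beta$, up to a unit. What remains is $k[b^{\pm p}]$, on the line $t=0$. The spectral sequence is conditionally convergent and collapses at a finite page, so it converges strongly.
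\end{proof}

\begin{corollary}\label{cor:Fp}
There is an $\bE_2$-map $\bF_p\to(\ell^{tC_p})^{h\Gamma}$.
\end{corollary}
\begin{proof}
The homotopy of $\ell^{tC_p}$ is concentrated in degrees divisible by $2p$, and $\Gamma$ has cohomological dimension $p-1$ at $p$. So $\pi_0(\ell^{tC_p})^{h\Gamma}=k^\Gamma$ has characteristic $p$. By the Hopkins--Mahowald theorem, $\bF_p$ is the free $p$-local $\bE_2$-ring with $p=0$; see~\cite[\S4]{MNN15}.
\end{proof}

\subsection{The exceptional sequence}
Let $e$ be $\ell$ or $E_0$. The \emph{Tate category} $\St(e)$ is the idempotent completion of $\Perf(e)^{hC_p}/\Perf(e[C_p])$. It is symmetric monoidal, has mapping spectra $\map_e(-,-)^{tC_p}$, and carries an action of $\Gamma$. Every $N_0$-equivariant perfect $e$-module defines an object of $\St(e)^{h\Gamma}$. We consider the objects
\[
X_0=e\,,\qquad X_1=\cO(-1)\,,\qquad\dots\,,\qquad X_{p-2}=\cO(2-p)\,.
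\]

\begin{theorem}\label{thm:exceptional}
Let $e$ be $\ell$ or $E_0$.
\begin{enumerate}[(i)]
\item For $i<j$ we have $\map_{\St(e)}(X_i,X_j)=0$.
\item Each ring $\pi_*\End_{\St(e)}(X_i)$ is $k[b^{\pm1}]$ or $k[b^{\pm p}]$.
\item The groups $\pi_m\map_{\St(e)}(X_i,X_j)$ are finite, and $\bZ^n\subset\Gamma$ acts unipotently on them.
\item The module $k$ lies in the thick subcategory of $\St(e)^{h\Gamma}$ generated by the $X_i$.
\item The $X_i$, and all bounded modules, lie in the thick subcategory of $\St(e)$ generated by $k$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $e=E_0$ we have $\map_e(X_i,X_j)=\cO(i-j)$. For $e=\ell$ and $i,j\ge1$, the sequence~\eqref{eq:layers} shows that $\map_e(X_i,X_j)$ is an extension of $\cO(i-j)$ and a shift of $\cO(i-j-1)$. It also shows that $\map_e(X_i,X_0)$ is a shift of $\cO(i-1)$, while $\map_e(X_0,X_j)=\cO(-j)$. Parts (i) and (ii) now follow from~\eqref{eq:gap} and Proposition~\ref{prop:field}. The same descriptions show that each group in (iii) has a finite filtration by subquotients of groups $\hat H^s(C_p;A_t)$. These are finite $p$-groups on which the action of $\bZ^n$ extends continuously to $\bZ_p^n$. This proves (iii).

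For (iv), consider the $N_0$-equivariant module $\tau_{\ge jd}(A\otimes Y)$. The skeleta of $Y$ filter it with layers $\Sigma^{id}\ell(j-i)$ for $0\le i\le p-1$. Its reduction to $E_0$ is a shift of $A_{jd}Y$, which is projective over $E_0[C_p]$. So it is perfect over $\ell[C_p]$, and vanishes in $\St(\ell)^{h\Gamma}$. Hence any $p-1$ consecutive modules $\ell(j)$ generate all of them. By~\eqref{eq:layers}, the $X_i$ generate $\ell(0),\dots,\ell(2-p)$, and so they generate all $\ell(j)$ and all $\cO(j)$. For $e=E_0$, the filtration of $A_{jd}Y$ shows in the same way that the $X_i$ generate all $\cO(j)$. Since $v_i$ is invariant modulo $(p,\dots,v_{i-1})$, the module $k=E_0/(p,v_1,\dots,v_{n-1})$ is an iterated equivariant cofiber of modules $\cO(j)$. This proves (iv).

For (v), note that $k$ generates all modules of finite length. The elements $p$ and $\prod_{g\in C_p}gu_i$ for $1\le i<n$ form an invariant system of parameters of $E_0$. They map to zero in the field $\hat H^0(C_p;E_0)=k$. So in $\St(E_0)$, every object is a retract of its Koszul complex on these elements, which has finite length. By restriction and Postnikov induction, this also treats the bounded $\ell$-modules. It remains to treat $\ell$ itself. The map $\ell(j)\to\ell$ corresponds to the image of $1$ in $\pi_0\ell(-j)^{tC_p}$. This vanishes for large $j$, since $\colim_j\ell(-j)^{tC_p}\simeq A^{tC_p}=0$ by~\cite[Lem.~I.2.6]{NS18}. So in $\St(\ell)$ the object $\ell$ is a retract of the bounded module $\ell/\ell(j)$.
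\end{proof}

\subsection{The unipotent part}
View $F=\Gamma/\bZ^n$ as a $\Gamma$-set. We let $\cU(e)\subseteq\St(e)^{h\Gamma}$ be generated by $k\otimes F_+$.

\begin{lemma}\label{lem:unipotent}
Let $B$ be an $\bE_1$-ring with $\Gamma$-action, and let $M$ be a module over the twisted group ring $B[\Gamma]$ that is perfect over $B$. If $\bZ^n$ acts locally unipotently on $\pi_*B$ and on $\pi_*M$, then $M$ lies in the thick subcategory generated by $B\otimes F_+$.
\end{lemma}
\begin{proof}
Both modules are compact, because $(-)^{h\Gamma}$ preserves colimits of $p$-local spectra. So it suffices to show that $M$ lies in the localizing subcategory generated by $B\otimes F_+$. Let $M'$ be the cofiber of the corresponding colocalization of $M$. Then $\bZ^n$ acts locally unipotently on $\pi_*M'$, and
\[
(M')^{h\bZ^n}\simeq\map_{B[\Gamma]}(B\otimes F_+,M')=0\,.
\]
This spectrum is the iterated fiber of the maps $g-1$, for $g$ in a basis of $\bZ^n$. A self-map that is locally nilpotent on homotopy groups is an equivalence only on the zero spectrum. Hence $M'=0$.
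\end{proof}

\begin{theorem}\label{thm:U}
The categories $\cU(\ell)$ and $\cU(E_0)$ are trace-bounded. Each has a semiorthogonal decomposition into $p-1$ categories that are $\bF_p$-linear.
\end{theorem}
\begin{proof}
By parts (iii) and (iv) of Theorem~\ref{thm:exceptional}, the group $\bZ^n$ acts unipotently on the homotopy groups of $\map_{\St(e)}(k,k)$ and $\map_{\St(e)}(k,X_i)$. By part (v), we can apply Lemma~\ref{lem:unipotent} with $B=\End_{\St(e)}(k)^{\mathrm{op}}$ to see that $X_i\otimes F_+$ lies in $\cU(e)$. By part (iv), these objects generate $\cU(e)$. By part (i), the categories $\cU_i$ that they generate individually form a semiorthogonal decomposition.

Fix $i$ and let $B=\End_{\St(e)}(X_i)^{\mathrm{op}}$. Then $\cU_i$ is the thick subcategory of $B[\Gamma]$-modules generated by $B\otimes F_+$. The ring $B$ is a $\Gamma$-equivariant $\ell^{tC_p}$-algebra. So $B[\Gamma]$ is an algebra over $(\ell^{tC_p})^{h\Gamma}$, and hence an $\bF_p$-algebra by Corollary~\ref{cor:Fp}.

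By part (ii), $\pi_0B[\Gamma]$ is the twisted group ring $k[\Gamma]$, which is Noetherian of finite global dimension. Let $\cA'$ consist of its finite modules on which $\bZ^n$ acts unipotently. Then $(B[\Gamma],\cA')$ is a periodic pair with vanishing singularity categories, and Proposition~\ref{prop:T} applies to it. The modules
\[
P_m=\tau_{\ge0}B\otimes(\Gamma/p^m\bZ^n)_+
\]
are perfect of Tor-amplitude in $[0,n]$, have homotopy groups in $\cA'$, and corepresent $(-)^{hp^m\bZ^n}$. For $M\in\cA'$ we have $\colim_mM^{hp^m\bZ^n}\simeq M$. So the pair has enough perfect modules by Lemma~\ref{lem:enough}. Its category $\cC$ contains $B\otimes F_+$, and equals $\cU_i$ by Lemma~\ref{lem:unipotent}. Corollary~\ref{cor:model} shows that $\cU_i$ is trace-bounded.
\end{proof}

\section{The Lichtenbaum--Quillen property}\label{sec:final}
It remains to identify the singularity categories of the pair $(R,\cA)$ from Section~\ref{sec:Kn} with the categories just studied.

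\begin{proposition}\label{prop:Sg}
For $n=p-1$, restriction to $N_0$ induces equivalences $\Sg\simeq\cU(\ell)$ and $\Sg_0\simeq\cU(E_0)$ after idempotent completion.
\end{proposition}
\begin{proof}
We treat $\Sg$; the proof for $\Sg_0$ is obtained by replacing $(r,\ell)$ with $(\Lambda,E_0)$. The actions of $A$ and $N_0$ on $A$ give a ring map $\ell[N_0]\to r$, and $E_0\otimes_\ell r\simeq\Lambda$. Objects of $\cT$ are perfect over $\ell$. For $P\in\cP$, the complex $\Lambda\otimes_rP$ has finite homotopy, and has finite Tor-dimension over $E_0[C_p]$ because $\Lambda$ is flat over that ring. So $P$ is perfect over $\ell[C_p]$. We obtain a functor
\[
\rho\colon\Sg\longrightarrow\St(\ell)^{h\Gamma}.
\]

Since $\cT$ generates $\Sg$, it suffices to check full faithfulness on objects $M,M'\in\cT$. Let $\Theta(M,M')$ be the fiber of $\map_r(M,M')\to\map(\rho M,\rho M')$. If $M'$ is discrete, this is the fiber of the map in Lemma~\ref{lem:Ext} for the bounded complex $\Lambda\otimes_rM$ and the module $M'$. Hence there is a constant $c_M$ such that $\Theta(M,M')$ is $(m-c_M)$-connective whenever $M'\in\cT$ is $m$-connective.

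The pair has enough perfect modules, and the proof of Lemma~\ref{lem:enough} applies to targets in $\cT$ as well. So an $m$-connective object of $\cT$ receives a $\pi_m$-surjection from an $m$-connective $P\in\cP$. This map factors through $r/I^j\otimes_rP\in\cP\cap\cT$ for large $j$. (Over $\Lambda$, use the modules $\Lambda\otimes_rP_i$ from Proposition~\ref{prop:Kn} instead.) Taking cofibers repeatedly gives a sequence
\[
M'=M'_0\to M'_1\to M'_2\to\cdots
\]
in $\cT$, with fibers in $\cP$ and with connectivity tending to infinity. Then $\colim_m\map_r(P,M'_m)=0$ for all $P\in\cP$, so
\[
\map_{\Sg}(M,M')\simeq\colim_m\map_r(M,M'_m)\,.
\]
We also have $\rho M'\simeq\rho M'_m$ and $\colim_m\Theta(M,M'_m)=0$. Thus $\rho$ is fully faithful.

The normal pro-$p$ subgroup $N_1=C_p\times\bZ_p^n$ of $N$ acts trivially on each simple $E_0\tw N$-module. Such a module is therefore a summand of $k\otimes F_+$, and so $\rho$ lands in $\cU(\ell)$. Conversely, choose an open normal subgroup $H\subset G$ with $H\cap N\subseteq N_1$. The $N$-set $G/N_1H$ contains the orbit $N/N_1=F$. So the restriction of the finite $\Lambda$-module $k\otimes(G/N_1H)_+$ has $k\otimes F_+$ as a summand.
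\end{proof}

\begin{corollary}\label{cor:final}
If $n$ is tame or $n=p-1$, then $\cD$ is trace-bounded and $K(\cpt n)$ is negligible.
\end{corollary}
\begin{proof}
For tame $n$ the singularity categories vanish by Corollary~\ref{cor:pd}. For $n=p-1$ they are trace-bounded by Proposition~\ref{prop:Sg} and Theorem~\ref{thm:U}. By Propositions~\ref{prop:T} and~\ref{prop:Kn}, Corollary~\ref{cor:model} applies, so $\cD$ and $\cC$ are trace-bounded. If $V$ has type $n+1$, then $V$ annihilates the mapping spectra of $\cC$. Hence $V\otimes\THH(\cC)=0$ and $V\otimes\TC(\cC)=0$. So $K(\cC)\simeq K(\cpt n)$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\cite[\S6]{HSt99} there are localization sequences
\[
\cpt n\longrightarrow\Perf(L_n\bS)\longrightarrow\Perf(L_{n-1}\bS)\,,
\]
and $K(L_0\bS)=K(\bQ)$ is negligible by~\cite{Voe11}. Every height between $1$ and $2p-3$ is tame or equal to $p-1$. So Corollary~\ref{cor:final} shows that $K(L_n\bS)$ is negligible for $n\le2p-3$.

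Let $W$ be $K(L_n\bS)$, or $K(\cpt n)$ with $n=p-1$. By~\cite{CMNN24}, the $K$-theory of an $L_n^f$-local category is $T(j)$-acyclic for $j\ge n+2$. The fiber of $W\to L^f_{n+1}W$ is therefore $T(j)$-acyclic for all $j\ge0$. It is also negligible, so it is bounded above by Lemma~\ref{lem:type}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
The fiber of the left-hand map is $V\otimes K(\cT)$, which is bounded. The spectrum $\Kinv(\cD)$ is negligible by Corollary~\ref{cor:final}. It is a finite extension of $\Kinv(\cP_0)$ and the spectra $\Kinv(\cU_i)$. These come from $\bZ$-linear categories, so they are $K(\bZ)$-modules, and hence $T(j)$-acyclic for $j\ge2$ by Mitchell's theorem~\cite{Mit90}. Now apply Lemma~\ref{lem:type}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EO}]
The map $B\to A$ is a faithful $C_p$-Galois extension~\cite[\S3]{HMS17}, so $\Perf(B)\simeq\Perf(A[C_p])$. We use the periodic pair with $R=A[C_p]$ and $\Lambda=E_0[C_p]$, where $\cA$ consists of all finitely generated modules. Here $\cP=\Perf(r)$, so the pair has enough perfect modules and $\cC=\Perf(R)$.

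By Theorem~\ref{thm:exceptional}, its singularity categories are, up to idempotent completion, the subcategories of $\St(\ell)$ and $\St(E_0)$ generated by the $X_i$. The proof of Theorem~\ref{thm:U}, with $\Gamma$ replaced by the trivial group, shows that they are trace-bounded. Part (v) of Theorem~\ref{thm:exceptional} also shows that $\Lambda\oplus k$ generates $\cT_0$ and $\cT$. It remains to show that these two categories have negligible $K$ and $\TC$. The theorem then follows from Corollary~\ref{cor:model}, as in the proofs of Corollary~\ref{cor:final} and Theorem~\ref{thm:main}.

Both categories have the $K$-theory of finitely generated $\Lambda$-modules. Filter this by dimension of support in $\mathrm{Spec}(E_0^{C_p})$. The layers are sums of $K$-theory spectra of finite extensions of residue fields. Those of characteristic $p$ have $p$-rank at most $n$, and those of characteristic zero have $p$-cohomological dimension at most $n+1$ \cite{GO08}. By~\cite{GL00} and~\cite{Voe11}, their $K$-theory spectra are uniformly bounded above after smashing with a fixed complex of type $2$.

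For $\TC$ we use Lemma~\ref{lem:reduce}. Since $\hat H^0(C_p;E_0)=k$, the group $C_p$ acts freely on the punctured spectrum of $E_0/p$. The quotient $Z$ is a regular $F$-finite scheme. There is a localization sequence $\cS'\to\cS\to\Perf(Z)$, where $\cS'$ is generated by $k$. In particular $\cS$ has a generator. The sequence is preserved by the autoequivalences $\omega^j$, so it induces a cofiber sequence of the spectra $\Phi(\omega^j)$. The term for $\cS'$ is bounded above by Proposition~\ref{prop:linear}(ii). For $Z$, Zariski descent reduces us to an affine open subscheme on which $\omega^j$ is trivial. There $\Phi(\id)$ is bounded above by the Segal conjecture for regular $F$-finite rings~\cite[\S5]{Mat21}. Together with Proposition~\ref{prop:linear}(i), this shows that the endofunctors $\omega^j$ of $\cS$ are admissible.
\end{proof}

\end{document}
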